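\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exam}[equation]{Example}

\newcommand{\KK}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\bb}{\mathfrak b}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\Roots}{\mathsf R}
\DeclareMathOperator{\Kdim}{\mathsf{Kdim}}
\DeclareMathOperator{\GK}{\mathsf{GKdim}}
\DeclareMathOperator{\Ch}{\mathsf{Ch}}

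\title{The Krull dimension of the enveloping algebra\\ of a finite-dimensional Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we prove that the Krull dimension of the enveloping algebra of any finite-dimensional Lie algebra over an algebraically closed field of characteristic zero is the dimension of a maximal solvable subalgebra. The solvable case is classical and the semisimple case is due to Levasseur. We also compute the Krull dimension of every factor ring of the enveloping algebra of a complex semisimple Lie algebra. Both upper bounds come from a construction which resembles the realization of a Smith algebra in the Weyl algebra.
\newline\newline
\textbf{MSC Numbers (2020)}: Primary 16P60, 17B35; Secondary 16S30, 16S32
\hfill\newline
\textbf{Keywords}: Krull dimension, enveloping algebra, Smith algebra, differential operator
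\end{abstract}

\section{Introduction}

In~\cite{RG67}, Rentschler and Gabriel extended the Krull dimension to noncommutative noetherian rings, by measuring how far the lattice of left ideals is from satisfying the descending chain condition. Enveloping algebras were among the first examples. If $\g$ is a finite-dimensional Lie algebra and $\bb$ is a Borel (that is, maximal solvable) subalgebra, then the Poincar\'e--Birkhoff--Witt theorem gives
\[
\dim\bb\le\Kdim U(\g)\le\dim\g .
\]
This determines the Krull dimension only when $\g$ is solvable.

Smith~\cite{Sm81} showed that $\Kdim U(\mathfrak{sl}_2)=2$, and the lower bound was conjectured to be the true value for all semisimple Lie algebras. Levasseur verified this for $\mathfrak{sl}_3$ in~\cite{Le86} and proved the conjecture in~\cite{Le02}, using the work of Bezrukavnikov, Braverman and Positselskii~\cite{BBP02} on the base affine space. An affinoid analog was obtained in~\cite{AG13}. To our knowledge, the problem has remained open for a general Lie algebra $\g=\s\ltimes\mathfrak r$, with Levi factor $\s$ and radical $\mathfrak r$. The two known cases do not combine in the obvious way. The radical usually has no complete $\s$-stable flag, so its elements cannot be adjoined to $U(\s)$ by successive Ore extensions, and the center of $U(\s)$ is not central in $U(\g)$. A companion problem is to find the Krull dimension of the factor rings of $U(\s)$; see \cite{Le82,Sm83}, and also \cite{JS84,HS85} for primitive factor rings.

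Our approach has a parallel in the work of Futorny, Lopes and Mendon\c ca~\cite{FLM} on the algebras introduced by Smith in~\cite{Sm90}. They realize a relation $xy=u(h)+C$ by differential operators after marking one root of $u+C$, and they control submodules through the position of the roots in their integer chains. In particular, if the marked root is the last one in its chain, then the lowering operator $x$ undoes the multiplication operator $y$. In~\cite{FLM} this produces simple modules which are free over $\KK[h]$, a subject pursued in \cite{LN25,GNZ26}. Here we use a similar device to show that no element of any $\s$-module is lost on passing to differential operators. No finiteness condition or central character is required, so the result applies to modules restricted from $\g$.

In this paper, we deduce that
\[
\Kdim U(\g)=\dim\bb
\]
for every finite-dimensional Lie algebra $\g$ (Theorem~\ref{T:main}). The answer over any field of characteristic zero, and for Lie superalgebras, follows. We also prove that
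\[
\Kdim U(\s)/P=\tfrac12\big(\GK U(\s)/P+\GK Z/(P\cap Z)\big)
\]
for every prime ideal $P$ of $U(\s)$, where $\s$ is complex semisimple and $Z$ is the center of $U(\s)$ (Theorem~\ref{T:factor}). This gives the Krull dimension of all factor rings of $U(\s)$. The case $P=0$ is Levasseur's theorem, and we claim no novelty when $P$ is primitive.

Several ingredients have earlier sources. In higher rank, separating an extreme weight by central elements is the device used by Beilinson and Bernstein~\cite{BB81}. Identities like the one in Lemma~\ref{L:lower} appear in \cite{Ka85,BBP02}, and Theorem~\ref{T:detect} can also be derived from~\cite{BBP02}; our proof needs no Fourier transforms. Bounding $\Kdim U(\s)$ by means of the base affine space is Levasseur's idea, and the use of the maximality principle in Section~\ref{S:factor} follows Gabber's proof of catenarity (see \cite[Chapter~9]{KL00}). The step which reaches arbitrary Lie algebras is Lemma~\ref{L:transfer}.

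\paragraph{Notations and conventions.}\hfill

Unless stated otherwise, the base field $\KK$ is algebraically closed of characteristic zero and modules are left modules. The Weyl algebra $A_m$ has generators $t_1,\dots,t_m,\partial_1,\dots,\partial_m$, and $D(Y)$ is the ring of differential operators on a smooth variety $Y$. We set $\GK 0=-\infty$.

The Krull dimension of a noetherian module is the deviation of its lattice of submodules, and that of a ring is the Krull dimension of its left regular module. We will use the following standard facts (see \cite[Chapter~6]{MR01} for the first three).
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} If there is a strictly increasing map from a poset to a finite product of posets of deviation at most $k$, then its deviation is at most $k$.
\item\label{K2} If a noetherian module $M$ has an injective endomorphism with nonzero cokernel $M'$, then $\Kdim M\ge\Kdim M'+1$.
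\item\label{K3} If $\Lambda$ is an $\mathbb N$-filtered ring with $\operatorname{gr}\Lambda$ noetherian, then $\Kdim\Lambda\le\Kdim\operatorname{gr}\Lambda$.
\item\label{K4} If $Y$ is smooth, irreducible and affine, and $M\ne0$ is a finitely generated $D(Y)$-module with characteristic variety $\Ch M$, then $\Kdim M\le\dim\Ch M-\dim Y$. In particular, $\Kdim D(Y)\le\dim Y$.
\end{enumerate}
For~\ref{K4}, additivity of multiplicities shows that, in a descending chain of submodules of $M$, only finitely many factors have a characteristic variety of dimension $\dim\Ch M$. The bound follows by induction, starting from Bernstein's inequality.

\section{The base affine space}

We begin with a rank one computation, for comparison. Fix a nonconstant $u\in\KK[h]$ and $C\in\KK$. The corresponding central quotient of the Smith algebra has relations
\[
[h,y]=y,\quad [h,x]=-x,\quad xy=u(h)+C,\quad yx=u(h-1)+C .
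\]
Mark a root $\lambda$ of $u+C$, and let $h$ and $y$ act on $\KK[t]$ as $t\partial+\lambda+1$ and $t$. The operator $u(h-1)+C$ annihilates the cokernel of $y$, so $x=y^{-1}(u(h-1)+C)$ has polynomial coefficients. Up to rescaling, this is the case of \cite[Lemma~2.2]{FLM} in which all unmarked roots are assigned to $x$. We get
\begin{equation}\label{E:model}
x^ky^k\cdot1=\prod_{j=1}^k\big(u(\lambda+j)-u(\lambda)\big).
\end{equation}
If $\lambda$ is the last root of $u+C$ in $\lambda+\mathbb Z$, then no factor vanishes. This is what drives the simplicity statement in \cite[Theorem~2.5]{FLM}. Both steps have analogs in higher rank.

Let $\s\ne0$ be a semisimple Lie algebra, let $U=U(\s)$, and let $Z$ be the center of $U$. Let $G$ be the simply connected group with Lie algebra $\s$. Fix a Borel subgroup $TN$, with $T$ a maximal torus and $N$ unipotent, and let $\h$ and $\n$ be the Lie algebras of $T$ and $N$. The \emph{base affine space} is $X=G/N$, so $\dim X=\dim\s-\dim\n$.

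The groups $G$ and $T$ act on functions on $X$ by
\[
(g'\varphi)(gN)=\varphi(g'^{-1}gN)\quad\text{and}\quad(a\varphi)(gN)=\varphi(gaN).
\]
Differentiating, we get commuting morphisms from $U$ and from $U(\h)=\KK[\h^*]$ to $\D=D(X)$. For $u\in\KK[\h^*]$ we denote the resulting operator by $u(h)$. For $\nu\in\h^*$, the operator attached to the polynomial $\lambda\mapsto u(\lambda+\nu)$ is denoted by $u(h+\nu)$.

We recall the description of the algebra $\D^T$ of $T$-invariant operators (see \cite[\S3.2]{BB93} or \cite[\S3]{Mi93}). Every $z\in Z$ acts on $\OO_X$ as $u_z(h)$, where $z\mapsto u_z$ is a normalization of the Harish-Chandra morphism. It makes $\KK[\h^*]$ a free $Z$-module of finite rank, and multiplication gives an isomorphism
\begin{equation}\label{E:invariants}
\KK[\h^*]\otimes_ZU\simeq\D^T .
\end{equation}
These statements are defined over $\mathbb Q$ and are unaffected by field extension, so they hold over $\KK$. Since $T$ acts rationally on $\D$ and fixes the image of $U$, the right $U$-module $\D^T$ is a direct summand of $\D$.

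The next lemma is the analog of~\eqref{E:model}.

\begin{lemma}\label{L:lower}
Let $E$ be a finite-dimensional simple $\s$-module with highest weight vector $v$. Let $\nu_1,\dots,\nu_n$ be its weights, listed with multiplicity, with $\nu_1$ the highest. Let $y_1,\dots,y_n\in\OO(X)$ be the coordinates of the map $gN\mapsto gv$ in a basis of $E$. For every $z\in Z$ there exist $x_1,\dots,x_n\in\D$ such that
\[
\sum_{i=1}^nx_iy_i=\prod_{j=2}^n\big(u_z(h)-u_z(h+\nu_1-\nu_j)\big).
\]
\end{lemma}
\begin{proof}
Let $\F=E\otimes\OO_X$ be the sheaf of $E$-valued functions, with $G$ acting diagonally and $T$ acting on the second factor only. Then $z$ and the elements of $\KK[\h^*]$ act on $\F$ by commuting matrices with entries in $\D$.

After reordering $\nu_2,\dots,\nu_n$, choose a basis $v_1=v,v_2,\dots,v_n$ of $E$, with $v_j$ of weight $\nu_j$, such that each $E_j=\operatorname{span}\{v_1,\dots,v_j\}$ is $TN$-stable. Let $\F_j\subseteq\F$ consist of the sections $\psi$ with $g^{-1}\psi(gN)\in E_j$, and set $\F_0=0$. These subbundles are stable under $G$ and $T$.

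For a section $\psi$ of $\F_j$, let $\psi_j(g)$ be the coefficient of $v_j$ in $g^{-1}\psi(gN)$. As $N$ acts trivially on $E_j/E_{j-1}$, it depends only on $gN$, and $\psi\mapsto\psi_j$ is a $G$-equivariant isomorphism $\F_j/\F_{j-1}\simeq\OO_X$. For $a\in T$ we have $(a\psi)_j=\nu_j(a)\,a\psi_j$. Under this isomorphism, therefore, the action of $z$ becomes $u_z(h)$, and the action of any $u\in\KK[\h^*]$ becomes $u(h+\nu_j)$. It follows that the operator $z-u_z(h-\nu_j)$ on $\F$ maps $\F_j$ into $\F_{j-1}$. Hence
\[
Q=\prod_{j=2}^n\big(z-u_z(h-\nu_j)\big)
\]
maps $\F$ into $\F_1$.

Define $y\colon\OO_X\to\F$ by $(y\varphi)(gN)=\varphi(gN)\,gv$. This is the column with entries $y_i$, and it is inverse to the isomorphism $\F_1\simeq\OO_X$ above. Thus $Q$ annihilates the cokernel of $y$, and we can define $x=y^{-1}Q\colon\F\to\OO_X$. On the open set where $y_i\ne0$, the map $x$ is the $i$-th row of $Q$ multiplied on the left by $y_i^{-1}$. These open sets cover $X$, so $x$ is a row with entries $x_1,\dots,x_n\in\D$. Finally, $xy=y^{-1}Qy$ is computed by the case $j=1$ of the previous paragraph, which gives the stated product.
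\end{proof}

\begin{exam}
Let $\s=\mathfrak{sl}_2$ and $E=\KK^2$. Then $X=\KK^2\setminus\{0\}$, $y_i=t_i$ and $h=t_1\partial_1+t_2\partial_2$. A suitable Casimir element has $u_z(h)=h(h+2)$, and the identity holds with $x_i=-4\partial_i$:
\[
-4(\partial_1t_1+\partial_2t_2)=-4(h+2)=u_z(h)-u_z(h+2).
\]
\end{exam}

Next we introduce the substitutes for the roots of $u+C$ and for their integer chains.

\begin{defn}
For a maximal ideal $\m$ of $Z$, let
\[
\Roots_\m=\{\lambda\in\h^*\mid u_z(\lambda)=0\text{ for all }z\in\m\},
\]
a nonempty finite set. We order $\h^*$ by setting $\lambda\preccurlyeq\lambda'$ if $\lambda'-\lambda$ is a (possibly empty) sum of weights of $\n$.
\end{defn}

Let $\rho$ be the sum of the fundamental weights, and let $v_\rho$ be a highest weight vector of the simple module $E_\rho$ of highest weight $\rho$. Denote by $f_1,\dots,f_\ell$ the coordinates of $gN\mapsto gv_\rho$, and set $X_i=\{f_i\ne0\}$. These open sets cover $X$. They are affine, because $G/TN$ embeds as a closed subvariety of $\mathbb P(E_\rho)$ and $X\to G/TN$ is a $T$-torsor.

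\begin{thm}\label{T:detect}
Let $M$ be an arbitrary $U$-module and let $0\ne w\in M$. Then $1\otimes w\ne0$ in $D(X_i)\otimes_UM$, for some $i$.
\end{thm}
\begin{proof}
Suppose not. The sheaf of differential operators is quasi-coherent as a left $\OO_X$-module, so $D(X_i)\otimes_UM$ is the localization of the $\OO(X)$-module $\D\otimes_UM$ at $f_i$. Hence $1\otimes w\in\D\otimes_UM$ is annihilated by a power of each $f_i$. For some $k\ge1$, it is then annihilated by all monomials of degree $k$ in the $f_i$.

Let $E\subseteq E_\rho^{\otimes k}$ be the simple submodule generated by $v=v_\rho^{\otimes k}$. The corresponding functions $y_i$ are linear combinations of these monomials. By Lemma~\ref{L:lower}, for all $z\in Z$ we have
\[
b_z(h)\otimes w=0,\quad\text{where}\quad b_z(\lambda)=\prod_{j=2}^n\big(u_z(\lambda)-u_z(\lambda+\nu_1-\nu_j)\big).
\]
This equality holds in the direct summand $\D^T\otimes_UM$, which is $\KK[\h^*]\otimes_ZM$ by~\eqref{E:invariants}.

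Let $\mathfrak a$ be the annihilator of $w$ in $Z$, and choose a maximal ideal $\m\supseteq\mathfrak a$. By flatness, the inclusion $Zw\subseteq M$ induces an injection of $\KK[\h^*]/\mathfrak a\KK[\h^*]$ in $\KK[\h^*]\otimes_ZM$. Thus $b_z\in\mathfrak a\KK[\h^*]$, and every $b_z$ vanishes on $\Roots_\m$.

Now mark an element $\lambda\in\Roots_\m$ which is maximal for $\preccurlyeq$. For $j\ge2$, the weight $\lambda+\nu_1-\nu_j$ is strictly larger than $\lambda$, so it is not in $\Roots_\m$. Hence the linear form $z\mapsto u_z(\lambda+\nu_1-\nu_j)$ is nonzero on $\m$. As $\KK$ is infinite, there is $z\in\m$ at which none of these finitely many forms vanishes. Since $u_z(\lambda)=0$, we get $b_z(\lambda)\ne0$, a contradiction.
\end{proof}

\section{The left ideals of $U(\g)$}

In this section we embed the poset of left ideals of an enveloping algebra in a product of posets of left ideals of rings of differential operators. We treat abelian radicals first, and reach the general case by a filtration.

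\subsection{The Lie algebras $\s\ltimes V$}

Let $V$ be an $\s$-module with basis $t_1,\dots,t_m$, and let $\g=\s\ltimes V$, with $V$ an abelian ideal. Each $\xi\in\s$ acts on $U(V)=\KK[t_1,\dots,t_m]$ by the derivation $\xi_V=\sum_j[\xi,t_j]\partial_j\in A_m$. Since $\xi$ has trace zero on $V$, we can also write
\begin{equation}\label{E:trace}
\xi_V=\sum_{j=1}^m\partial_j\,[\xi,t_j]\in K,\quad\text{where}\quad K=\sum_{j=1}^m\partial_jA_m .
\end{equation}
For $1\le i\le\ell$, set $\E_i=D(X_i)\otimes A_m=D(X_i\times\mathbb A^m)$. There is a morphism of algebras $\Phi_i\colon U(\g)\to\E_i$ such that
\[
\xi\mapsto\xi\otimes1+1\otimes\xi_V\quad(\xi\in\s)\qquad\text{and}\qquad t_j\mapsto1\otimes t_j .
\]

\begin{lemma}\label{L:transfer}
There is a morphism of right $U(\g)$-modules $\E_i\to D(X_i)\otimes_UU(\g)$ which maps $1$ to $1\otimes1$.
\end{lemma}
\begin{proof}
The subspace $K_i=D(X_i)\otimes K$ is a right ideal of $\E_i$. Consider the map
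\[
\Psi\colon D(X_i)\otimes_UU(\g)\longrightarrow\E_i/K_i,\qquad\delta\otimes a\longmapsto(\delta\otimes1)\Phi_i(a)+K_i .
\]
It is well defined because, for $\xi\in\s$, \eqref{E:trace} gives
\[
(\delta\otimes1)\Phi_i(\xi a)-(\delta\xi\otimes1)\Phi_i(a)=(\delta\otimes\xi_V)\Phi_i(a)\in K_i .
\]
It is clearly right $U(\g)$-linear. Now $U(\g)=U\otimes\KK[t_1,\dots,t_m]$ as a left $U$-module, and $A_m=K\oplus\KK[t_1,\dots,t_m]$. These decompositions identify both the source and the target of $\Psi$ with $D(X_i)\otimes\KK[t_1,\dots,t_m]$, and they identify $\Psi$ with the identity. The required morphism is the projection $\E_i\to\E_i/K_i$ followed by $\Psi^{-1}$.
\end{proof}

\begin{prop}\label{P:ideals}
Let $\g=\s\ltimes V$. Every left ideal $J$ of $U(\g)$ satisfies
\[
J=\bigcap_{i=1}^\ell\Phi_i^{-1}\big(\E_i\Phi_i(J)\big).
\]
Consequently, $\Kdim U(\g)\le\dim\g-\dim\n$.
\end{prop}
\begin{proof}
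One inclusion is clear. For the other, suppose that $\Phi_i(a)\in\E_i\Phi_i(J)$ for all $i$, and let $w$ be the class of $a$ in $M=U(\g)/J$. Then $1\otimes w=0$ in $\E_i\otimes_{U(\g)}M$. Tensoring the morphism of Lemma~\ref{L:transfer} with $M$, we get $1\otimes w=0$ in $D(X_i)\otimes_UM$, for all $i$. Theorem~\ref{T:detect}, applied to the restriction of $M$ to $U$, gives $w=0$. So $a\in J$.

Therefore the map $J\mapsto(\E_i\Phi_i(J))_i$ is strictly increasing. By \ref{K1} and~\ref{K4}, we obtain $\Kdim U(\g)\le\dim X+m=\dim\g-\dim\n$.
\end{proof}

\subsection{The Krull dimension of $U(\g)$}

The passage to an arbitrary radical uses only a PBW basis, so we state it for filtered deformations of polynomial algebras.

\begin{prop}\label{P:filtered}
Let $\Lambda=\bigcup_{k\ge0}\Lambda_k$ be a filtered algebra with $\Lambda_0=\KK$, such that $\operatorname{gr}\Lambda$ is a commutative polynomial algebra on $r$ homogeneous generators. Suppose that $\Lambda_1$ contains $\s$ as a Lie subalgebra. Then $\Kdim\Lambda\le r-\dim\n$.
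\end{prop}
\begin{proof}
The spaces $\Lambda_k$ are finite dimensional and stable under $\operatorname{ad}\s$, and $\s\cap\Lambda_0=0$. By complete reducibility, we can choose $\operatorname{ad}\s$-stable subspaces $V_k\subseteq\Lambda_k$, for $k\ge1$, with $V_k\cap\Lambda_{k-1}=0$, such that taking symbols identifies $\s\oplus V$ with a space of free generators of $\operatorname{gr}\Lambda$. Here $V=\bigoplus_kV_k$. Take an ordered basis of $V$ which is a union of bases of the $V_k$, and give the elements of $V_k$ degree $k$. The ordered monomials in this basis form a basis of $\Lambda$ as a left $U$-module.

Set $\Lambda'_k=U\Lambda_k$. As $\Lambda_k$ is $\operatorname{ad}\s$-stable, we have $U\Lambda_k=\Lambda_kU$, so this is again an algebra filtration. Moreover, $\Lambda'_k$ is the free $U$-module on the ordered monomials of degree at most $k$. Since $[\s,V_k]\subseteq V_k$ and $[V_j,V_k]\subseteq\Lambda'_{j+k-1}$, there is a morphism from $U(\s\ltimes V)$ to the new associated graded algebra. It takes a PBW basis to a basis, so it is an isomorphism. Now apply \ref{K3} and Proposition~\ref{P:ideals}, noting that $\dim(\s\ltimes V)=r$.
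\end{proof}

We can now prove our main result.

\begin{thm}\label{T:main}
Let $\g$ be a finite-dimensional Lie algebra over $\KK$ and let $\bb$ be a Borel subalgebra of $\g$. Then $\Kdim U(\g)=\dim\bb$.
\end{thm}
\begin{proof}
If $\g$ is solvable, then $\Kdim U(\g)\le\dim\g=\dim\bb$, by~\ref{K3}. Otherwise, let $\s$ be a Levi factor. Since $\bb$ is the inverse image in $\g$ of a Borel subalgebra of $\s$, we have $\dim\bb=\dim\g-\dim\n$. Proposition~\ref{P:filtered}, applied to the PBW filtration, gives $\Kdim U(\g)\le\dim\bb$.

We recall the proof of the opposite inequality. Choose subalgebras $0=\bb_0\subset\dots\subset\bb_k=\bb$, each an ideal of codimension one in the next, and set $M_j=U(\g)/U(\g)\bb_j\ne0$. Right multiplication by an element of $\bb_{j+1}\setminus\bb_j$ is an endomorphism of $M_j$ with cokernel $M_{j+1}$, and it is injective by the PBW theorem. By~\ref{K2}, $\Kdim M_0\ge k=\dim\bb$.
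\end{proof}

\begin{cor}
Let $\g$ be a finite-dimensional Lie algebra or Lie superalgebra over any field $F$ of characteristic zero, with even part $\g_0$. Then $\Kdim U(\g)$ is the dimension of a Borel subalgebra $\bb$ of $\overline F\otimes\g_0$.
\end{cor}
\begin{proof}
Let $R\subseteq R'$ be noetherian rings. By~\ref{K1}, $\Kdim R\le\Kdim R'$ if $R'$ is free as a right $R$-module, and $\Kdim R'\le\Kdim R$ if $R'$ is finitely generated as a left $R$-module. Both apply to $U(\g_0)\subseteq U(\g)$, so we may assume that $\g=\g_0$.

The first inequality and Theorem~\ref{T:main} give $\Kdim U(\g)\le\dim\bb$. Let $F'$ be a finite extension of $F$ over which $\bb$ is defined. The last paragraph of the proof of Theorem~\ref{T:main} is valid over $F'$, so $\dim\bb\le\Kdim U(F'\otimes\g)\le\Kdim U(\g)$.
\end{proof}

\begin{exam}
The enveloping algebra of the ten-dimensional Poincar\'e algebra has Krull dimension $8$, since its complexification has Levi factor $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. For the truncated current algebra $\s\otimes\KK[\epsilon]/(\epsilon^k)$, with $k\ge1$, the Krull dimension is $k\dim\s-\dim\n$. In general, $\Kdim U(\g)=\dim\g$ if and only if $\g$ is solvable.
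\end{exam}

\section{The factor rings of $U(\s)$}\label{S:factor}

Throughout this section, $\KK=\mathbb C$. For a proper ideal $I$ of $U$, let $\V(I)\subseteq\s^*$ be the zero set of $\operatorname{gr}I$, a $G$-stable cone, and set
\[
d(I)=\GK U/I=\dim\V(I)\quad\text{and}\quad c(I)=\GK Z/(I\cap Z).
\]
We use freely that the Gelfand--Kirillov dimension of finitely generated $U$-modules is exact, is an integer on nonzero modules, and drops on passing to the cokernel of an injective endomorphism (see~\cite{KL00}).

\subsection{The upper bound}

Let $\pi\colon\s^*\to\s^*/\!/G$ be the quotient map. Each fiber of $\pi$ is a finite union of orbits. For every coadjoint orbit $O$ we have
\begin{equation}\label{E:half}
\dim(O\cap\n^\perp)\le\tfrac12\dim O .
\end{equation}
Indeed, $O\cap\n^\perp$ lies in finitely many cosets of $(\h\oplus\n)^\perp$, and it meets each of them in a Lagrangian subvariety of $O$, by \cite[Theorem~3.3.7]{CG97}.

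\begin{lemma}\label{L:dimension}
For every proper ideal $I$ of $U$, we have $\dim(\V(I)\cap\n^\perp)\le\frac12(d(I)+c(I))$.
\end{lemma}
\begin{proof}
The set $\pi(\V(I))$ is contained in the zero set of $\operatorname{gr}(I\cap Z)$, which has dimension $c(I)$. Let $\Sigma_k$ be the union of the orbits of dimension $2k$ in $\V(I)$, a locally closed subset. Assume it is nonempty, and set $c_k=\dim\pi(\Sigma_k)\le c(I)$. The nonempty fibers of $\pi$ on $\Sigma_k$ have dimension $2k$, so $2k+c_k=\dim\Sigma_k\le d(I)$. By~\eqref{E:half}, its fibers on $\Sigma_k\cap\n^\perp$ have dimension at most $k$. Therefore
\[
\dim(\Sigma_k\cap\n^\perp)\le k+c_k=\tfrac12\big((2k+c_k)+c_k\big)\le\tfrac12\big(d(I)+c(I)\big).
\]
The finitely many sets $\Sigma_k$ cover $\V(I)$, and the lemma follows.
\end{proof}

\begin{prop}\label{P:upper}
For every proper ideal $I$ of $U$, we have $\Kdim U/I\le\frac12(d(I)+c(I))$.
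\end{prop}
\begin{proof}
By Proposition~\ref{P:ideals} with $V=0$, the poset of left ideals containing $I$ embeds in the product of the lattices of submodules of the $D(X_i)/D(X_i)I$. Taking symbols, we see that the characteristic varieties of these modules lie in the inverse image of $\V(I)$ under the moment map $T^*X=G\times^N\n^\perp\to\s^*$. This inverse image is $G\times^N(\V(I)\cap\n^\perp)$, of dimension $\dim X+\dim(\V(I)\cap\n^\perp)$. Now use \ref{K1}, \ref{K4} and Lemma~\ref{L:dimension}.
\end{proof}

\subsection{Descending chains in $U/P$}

Fix a prime ideal $P$ of $U$. Write $R=U/P$, $\overline Z=Z/(P\cap Z)$, $d=d(P)$ and $c=c(P)$. Then $\overline Z$ is an affine domain of dimension $c$.

\begin{lemma}\label{L:fiber}
There is a maximal ideal $\m$ of $\overline Z$ such that $R/\m R\ne0$ and $\GK R/\m R\le d-c$.
\end{lemma}
\begin{proof}
By complete reducibility, $\overline Z=R^G$ is a direct summand of the $\overline Z$-module $R$. So $R/\m R\ne0$ for every $\m$.

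Filter $R$ by giving $\overline Z$ degree zero and $\s$ degree one. The associated graded ring is a finitely generated commutative $\overline Z$-algebra. By generic flatness, there is $0\ne f\in\overline Z$ such that its graded pieces become flat after inverting $f$. Then $R_f$ is flat over $\overline Z_f$. Choose a smooth point $\m$ with $f\notin\m$. Multiplying $f$ by an element outside $\m$, we can assume that $\m\overline Z_f$ is generated by a regular sequence $z_1,\dots,z_c\in\m$.

Let $R_j$ be the image of $R$ in $R_f/(z_1,\dots,z_j)R_f$. By flatness, $z_{j+1}$ acts injectively on $R_j$. As $R_{j+1}$ is a quotient of $R_j/z_{j+1}R_j$, we get $\GK R_{j+1}\le\GK R_j-1$. Since $R_c=R/\m R$, the lemma follows.
\end{proof}

Fix such an $\m$. From now on, a \emph{bimodule} is a left $U$-module with a commuting right action of $\overline Z\otimes U(\n)$, and both $\Kdim$ and $\GK$ refer to the left action. The ring $R$ is a bimodule. Let $a_1,\dots,a_k$ be a list of generators of $\m$, followed by a basis of root vectors of $\n$ in order of nonincreasing height. In $\overline Z\otimes U(\n)$, each $a_i$ is central modulo the ideal generated by the preceding ones.

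By Duflo's theorem~\cite{Du77}, every primitive ideal of $U$ annihilates a simple highest weight module. Hence $R/\m R$ has a simple highest weight module $L$. We make $L$ a bimodule by letting every $a_i$ act as zero on the right. Evaluation at a highest weight vector is then a surjection of bimodules $R\to L$.

A nonzero $U$-module is \emph{$e$-pure} if all of its nonzero finitely generated submodules have Gelfand--Kirillov dimension $e$. We will need Gabber's maximality principle, in the following form.

\begin{thm}[{\cite[Theorem~1.14]{Bj89}}]\label{T:Gabber}
Let $M$ be a finitely generated submodule of an $e$-pure $U$-module $H$. Among the finitely generated submodules $M'$ with $M\subseteq M'\subseteq H$ and $\GK M'/M\le e-2$, there is a largest one.
\end{thm}

\begin{lemma}\label{L:chains}
Let $M$ be a bimodule isomorphic to a subquotient of the bimodule $R$. Assume that $M$ is $e$-pure and has the bimodule $L$ as a subquotient. Then $\Kdim M\ge e-\frac12(d-c)$.
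\end{lemma}
\begin{proof}
Notice that $M$ is noetherian as a left module. We prove the statement for those $M$ with $Ma_1=\dots=Ma_i=0$, by descending induction on $i$. The case $i=0$ is the lemma.

Suppose that $i=k$. The left and right actions of $Z$ agree on subquotients of $R$, so $M$ is annihilated on the left by the kernel $I$ of $U\to R/\m R$. Since $M\n=0$, the left action of $\n$ agrees with the adjoint action, which is locally finite. Thus $M$ is generated by a finite-dimensional $\n$-stable subspace, and its associated variety lies in $\V(I)\cap\n^\perp$. We have $c(I)=0$, and $d(I)\le d-c$ by the choice of $\m$. Lemma~\ref{L:dimension} gives $e\le\frac12(d-c)$, and the claim holds because $\Kdim M\ge0$.

Now let $i<k$ and $a=a_{i+1}$. Right multiplication by $a$ is a bimodule endomorphism of $M$. The kernels $H_j$ of its powers $a^j$ stabilize, say at $j=s$. The factors $H_{j+1}/H_j$ and $M/H_s$ are isomorphic to the subbimodules $H_{j+1}a^j$ and $Ma^s$ of $M$, and the simple bimodule $L$ is a subquotient of one of them. The former are annihilated by $a$. So if $L$ occurs in one of those, the induction hypothesis applied to it proves the claim. Otherwise we replace $M$ by $Ma^s$, and may assume that $a$ acts injectively.

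The bimodule $H=\bigcup_jMa^{-j}$, obtained by inverting $a$, is $e$-pure. Let $\widetilde M$ be the submodule given by Theorem~\ref{T:Gabber}. For $b\in\overline Z\otimes U(\n)$, the module $(\widetilde Mb+M)/M$ is a quotient of $\widetilde M/M$, so $\widetilde Mb\subseteq\widetilde M$. Thus $\widetilde M$ is a bimodule. Being finitely generated, it satisfies $\widetilde M\simeq\widetilde Ma^j\subseteq M$ for large $j$. Set
\[
M_1=\widetilde M/\widetilde Ma\simeq\widetilde Ma^{-1}/\widetilde M .
\]
This bimodule is isomorphic to a subquotient of $R$ and is annihilated by $a_1,\dots,a_{i+1}$.

We claim that $L$ is a subquotient of $M_1$. Write $L=M'/M''$, with subbimodules $M''\subseteq M'\subseteq\widetilde M$, so that $M'a\subseteq M''$. The left submodules $N_j=\{w\in\widetilde M\mid wa^j\in M'\}$ form an ascending chain. Hence $N_j=N_{j-1}$ for some $j\ge1$, and
\[
M'\cap\widetilde Ma^j=N_ja^j=N_{j-1}a^j\subseteq M'a\subseteq M''.
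\]
So $L$ is a subquotient of $\widetilde M/\widetilde Ma^j$. This bimodule has a finite filtration with all factors isomorphic to $M_1$, and the claim follows. In particular, $M_1\ne0$.

As $a$ acts injectively, $\GK M_1\le e-1$. By the maximality of $\widetilde M$, the module $M_1$ has no nonzero submodule of Gelfand--Kirillov dimension at most $e-2$. Therefore $M_1$ is $(e-1)$-pure. By \ref{K2} and the induction hypothesis,
\[
\Kdim M\ge\Kdim\widetilde M\ge1+\Kdim M_1\ge e-\tfrac12(d-c).\qedhere
\]
\end{proof}

Combining the two bounds, we obtain the desired formula.

\begin{thm}\label{T:factor}
Let $\s$ be a complex semisimple Lie algebra and let $P$ be a prime ideal of $U(\s)$. Then
\[
\Kdim U(\s)/P=\tfrac12\big(\GK U(\s)/P+\GK Z/(P\cap Z)\big).
\]
\end{thm}
\begin{proof}
The prime noetherian ring $R=U/P$ embeds, as a left module, in a finite direct sum of copies of any of its nonzero left ideals. So $R$ is $d$-pure, and Lemma~\ref{L:chains} gives $\Kdim R\ge d-\frac12(d-c)=\frac12(d+c)$. The opposite inequality is Proposition~\ref{P:upper}.
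\end{proof}

The Krull dimension of a noetherian ring is the largest Krull dimension of its factor rings by minimal primes (see \cite[\S6.3]{MR01}). This gives the general case.

\begin{cor}
For every proper ideal $I$ of $U(\s)$, the Krull dimension of $U(\s)/I$ is the maximum of $\frac12(d(P)+c(P))$, taken over the prime ideals $P$ which are minimal over $I$.
\end{cor}

\begin{thebibliography}{99}
\small

\bibitem{AG13} K.~Ardakov and I.~Grojnowski, Krull dimension of affinoid enveloping algebras of semisimple Lie algebras, \emph{Glasg. Math. J.} 55A (2013), 7--26.

\bibitem{BB81} A.~Beilinson and J.~Bernstein, Localisation de $\g$-modules, \emph{C. R. Acad. Sci. Paris S\'er. I} 292 (1981), 15--18.

\bibitem{BB93} A.~Beilinson and J.~Bernstein, A proof of Jantzen conjectures, \emph{Adv. Soviet Math.} 16, Part 1 (1993), 1--50.

\bibitem{BBP02} R.~Bezrukavnikov, A.~Braverman and L.~Positselskii, Gluing of abelian categories and differential operators on the basic affine space, \emph{J. Inst. Math. Jussieu} 1 (2002), 543--557.

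\bibitem{Bj89} J.-E.~Bj\"ork, The Auslander condition on Noetherian rings, Lecture Notes in Math. 1404, Springer, 1989, 137--173.

\bibitem{CG97} N.~Chriss and V.~Ginzburg, \emph{Representation Theory and Complex Geometry}, Birkh\"auser, 1997.

\bibitem{Du77} M.~Duflo, Sur la classification des id\'eaux primitifs dans l'alg\`ebre enveloppante d'une alg\`ebre de Lie semi-simple, \emph{Ann. of Math.} 105 (1977), 107--120.

\bibitem{FLM} V.~Futorny, S.~A.~Lopes and E.~M.~Mendon\c ca, Representations of Smith algebras which are free over the Cartan subalgebra, arXiv preprint, August 2023.

\bibitem{GNZ26} D.~Grantcharov, K.~Nguyen and K.~Zhao, On $U(\h)$-free modules of finite rank over $\mathfrak{sl}(2)$, arXiv:2606.28096.

\bibitem{HS85} T.~J.~Hodges and S.~P.~Smith, Sheaves of noncommutative algebras and the Beilinson--Bernstein equivalence of categories, \emph{Proc. Amer. Math. Soc.} 93 (1985), 379--386.

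\bibitem{JS84} A.~Joseph and J.~T.~Stafford, Modules of $\mathfrak k$-finite vectors over semi-simple Lie algebras, \emph{Proc. London Math. Soc.} 49 (1984), 361--384.

\bibitem{Ka85} M.~Kashiwara, The universal Verma module and the $b$-function, \emph{Adv. Stud. Pure Math.} 6 (1985), 67--81.

\bibitem{KL00} G.~R.~Krause and T.~H.~Lenagan, \emph{Growth of Algebras and Gelfand--Kirillov Dimension}, revised edition, Amer. Math. Soc., 2000.

\bibitem{Le82} T.~Levasseur, Sur la dimension de Krull de l'alg\`ebre enveloppante d'une alg\`ebre de Lie semi-simple, Lecture Notes in Math. 924, Springer, 1982, 173--183.

\bibitem{Le86} T.~Levasseur, La dimension de Krull de $U(\mathfrak{sl}(3))$, \emph{J. Algebra} 102 (1986), 39--59.

\bibitem{Le02} T.~Levasseur, Krull dimension of the enveloping algebra of a semisimple Lie algebra, \emph{Proc. Amer. Math. Soc.} 130 (2002), 3519--3523.

\bibitem{LN25} S.~A.~Lopes and J.~Nilsson, Lifting free modules to generalized Weyl algebras, arXiv:2512.01520.

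\bibitem{MR01} J.~C.~McConnell and J.~C.~Robson, \emph{Noncommutative Noetherian Rings}, revised edition, Amer. Math. Soc., 2001.

\bibitem{Mi93} D.~Mili\v ci\'c, Algebraic $\D$-modules and representation theory of semisimple Lie groups, \emph{Contemp. Math.} 154 (1993), 133--168.

\bibitem{RG67} R.~Rentschler and P.~Gabriel, Sur la dimension des anneaux et ensembles ordonn\'es, \emph{C. R. Acad. Sci. Paris S\'er. A} 265 (1967), 712--715.

\bibitem{Sm81} S.~P.~Smith, Krull dimension of the enveloping algebra of $\mathfrak{sl}(2,\mathbb C)$, \emph{J. Algebra} 71 (1981), 189--194.

\bibitem{Sm83} S.~P.~Smith, Krull dimension of factor rings of the enveloping algebra of a semi-simple Lie algebra, \emph{Math. Proc. Cambridge Philos. Soc.} 93 (1983), 459--466.

\bibitem{Sm90} S.~P.~Smith, A class of algebras similar to the enveloping algebra of $\mathfrak{sl}(2)$, \emph{Trans. Amer. Math. Soc.} 322 (1990), 285--314.

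\end{thebibliography}

\end{document}
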